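\documentclass[a4paper]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inddiff}{inddiff}
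\DeclareMathOperator*{\hocolim}{hocolim}

\title{On the full moduli spaces of positive scalar curvature metrics on spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(M\) be a closed connected spin manifold of dimension at least six.
We show that every path component of the quotient of the space of positive scalar curvature metrics on \(M\) by the whole diffeomorphism group has non-trivial homotopy groups and non-trivial homology groups in infinitely many degrees.
Nothing is assumed about the fundamental group of \(M\) or about the groups which act on \(M\).

Moreover, for an odd prime \(p\), we determine when the families over suspensions of \(B\Z/p\) which are detected by the index difference remain essential after dividing out the spin-preserving diffeomorphisms.
\end{abstract}

\section{Introduction}
\label{sec:intro}

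For a closed manifold \(M\), let \(\cR^+(M)\) be the space of its positive scalar curvature metrics, with the \(C^\infty\)-topology.
Every subgroup \(G\subset\Diff(M)\) gives a moduli space \(\cM_G^+(M)=\cR^+(M)/G\).
For \(G=\Diff(M)\) this is the \emph{full moduli space} \(\cM^+(M)\), whose points are the isometry classes of positive scalar curvature metrics.
The orientation-preserving diffeomorphisms give a space \(\cM_0^+(M)\), and the diffeomorphisms which fix a tangent frame give the \emph{observer moduli space} \(\cM^+_{ob}(M)\).
An introduction to these spaces can be found in \cite{TW}.

If \(M\) is a spin manifold of dimension \(n\), the main tool for their study is Hitchin's index difference
\[\inddiff:\cR^+(M)\rightarrow\Omega^{\infty+n+1}KO.\]
Hanke, Schick and Steimle \cite{HSS} used it to detect elements of infinite order in the higher homotopy groups of \(\cR^+(M)\).
Botvinnik, Ebert and Randal-Williams \cite{BERW} proved that it is surjective on all rational homotopy groups if \(n\geq 6\).
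Further results on the homotopy type of \(\cR^+(M)\) are contained in \cite{ERW} and \cite{EW}.
Wiemeler \cite{Wi} deduced from \cite{HSS} and \cite{BERW} that the observer moduli space of each of these manifolds, if non-empty, has infinitely many non-trivial rational homotopy groups.

The full moduli space is much less accessible, because metrics can have isometries.
The published results on its higher homotopy groups which we know of concern particular manifolds with little symmetry, such as those of Botvinnik, Hanke, Schick and Walsh \cite{BHSW}.
Similarly, the higher homotopy groups of \(\cM_0^+(M)\) are shown to be non-trivial in \cite{Wi} when no finite group acts non-trivially and orientation-preservingly on \(M\).
In the presence of symmetries, \cite{Wi} treats the fundamental group and leaves the higher groups open.
The problem of passing to the full moduli space is also raised in the introduction of \cite{HSS}.

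Our main result needs no hypothesis on symmetries.

\begin{theorem}
\label{thm:main}
Let \(M\) be a closed connected spin manifold of dimension \(n\geq 6\), and let \(G\subset\Diff(M)\) be a subgroup which contains the identity component.
Let \(Y\) be a path component of \(\cM_G^+(M)\) and let \(p\) be an odd prime. Then:
\begin{enumerate}
\item For infinitely many \(k\geq 2\), multiplication by \(p\) on \(\pi_k(Y)\) is not bijective.
\item For infinitely many \(k\), we have \(H_k(Y;\F_p)\neq 0\).
\end{enumerate}
In particular, every component of \(\cM^+(M)\) and of \(\cM_0^+(M)\) has infinitely many non-trivial homotopy groups, and no component is weakly equivalent to a finite dimensional complex.
\end{theorem}

The theorem does not specify the degrees \(k\), and it makes no assertion about rational homotopy groups.
Its proof uses families of metrics parametrized by suspensions of classifying spaces of \(p\)-groups, instead of spheres.
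For such families we can say exactly when the index difference survives in the moduli space.

\begin{theorem}
\label{thm:index}
In the situation of Theorem~\ref{thm:main}, assume that \(G\) preserves the orientation and the isomorphism class of the spin structure.
Let \(X\subset\cR^+(M)\) be the preimage of \(Y\), and let \(j\geq 2\) satisfy \(n+j\equiv 1 \bmod 4\).
Then the following are equivalent:
\begin{enumerate}
\item No element of order \(p\) in \(G\) fixes a metric in \(X\).
\item Every map \(S^j\wedge B\Z/p\rightarrow X\) with non-zero index difference remains essential in \(Y\).
\end{enumerate}
\end{theorem}

For example, it follows that the index difference does not factor up to homotopy through the component of the round metric in \(\cM_0^+(S^n)\).
So the proof of Theorem~\ref{thm:main} cannot simply push this map down to the moduli space.
It has two steps.

In the first step we show that suitable families are non-trivial in the homotopy quotient \(X_{hG}\), in a homological sense.
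The starting point is that a fixed polynomial in an Adams operation annihilates the index of every bundle whose base has bounded Lusternik--Schnirelmann category.
This is a \(K\)-theoretic relative of the criteria for \(\hat A\)-multiplicativity in \cite[Proposition 1.9]{HSS} and \cite[Lemma 2.3]{Wi}.
Lannes' theory of mapping spaces \cite{La} lets us draw homological conclusions from it without any knowledge of the mapping class group of \(M\).

In the second step we choose a group of isometries \((\Z/p)^r\) of maximal rank and insert one of these families at all points of a free orbit.
If \(r>0\), the result is null-homotopic in \(Y\) in \(2^r\) ways.
The null-homotopies fit together to a family with \(r\) additional parameters, and we show that this new family is essential.
Here we use the centralizer decomposition of Jackowski and McClure \cite{JM}.

The paper is organized as follows.
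Section~\ref{sec:lannes} contains the homotopy theory which we need.
In Section~\ref{sec:mult} we prove the vanishing result for the index, and in Section~\ref{sec:discs} we apply it to families supported in discs.
In Section~\ref{sec:slice} we compare \(X_{hG}\) with \(Y\).
The two theorems are proved in Section~\ref{sec:proofs}.

\section{Families parametrized by classifying spaces}
\label{sec:lannes}

Throughout the paper \(p\) is an odd prime, \(P=\Z/p\), and \(W=P^l\) for some \(l\geq 1\). These groups are written multiplicatively.
Cohomology has coefficients in \(\F_p\) unless stated otherwise, and \(\Z_p\) denotes the \(p\)-adic integers.
Spaces are replaced by CW approximations where necessary.
Diagrams are homotopy coherent, fiber products are homotopy fiber products, and a pair \((B,A)\) is an arbitrary map \(A\rightarrow B\).

\begin{definition}
A space \(Z\) is admissible if it has finitely many components, its fundamental groups are finite, and its higher homotopy groups are finite \(p\)-groups which vanish in large degrees.
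We put \(\cL Z=\Map(BW,Z)\).
\end{definition}

Admissible spaces are of finite type.
They are closed under finite homotopy limits, finite coverings and \(\Map(L,-)\) for \(L\) of finite type.
A fibration with admissible base and fibers has admissible total space.
In particular, the admissible spaces under a given space \(B\) form a cofiltered system.

We call a spectrum \(\bk\) \emph{\(p\)-finite} if its homotopy groups are finite \(p\)-groups and almost all of them vanish.
The spaces of such a spectrum are admissible. Hence
\begin{equation}
\label{eq:colim}
\varinjlim_{B\rightarrow Z}\bk^*(Z)\cong\bk^*(B).
\end{equation}

Lannes' functor \(T_W\) is the left adjoint of \(H^*(BW)\otimes-\) on unstable modules over the Steenrod algebra.
It is exact, commutes with colimits and with suspension, and is the identity on bounded modules \cite{La}.

\begin{lemma}
\label{lem:lannes}
For admissible \(Z\), the map \(T_WH^*(Z)\rightarrow H^*(\cL Z)\) induced by evaluation is an isomorphism.
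\end{lemma}
\begin{proof}
If the fundamental groups of \(Z\) are \(p\)-groups, this is Lannes' theorem \cite{La}; see also \cite{DS} and \cite{Mo}.
In general, let \(Z'\rightarrow Z\) be a covering which corresponds to a Sylow \(p\)-subgroup over each component.
The lemma holds for \(Z'\) and for \(Z''=Z'\times_ZZ'\).
By the transfer, \(H^*(Z)\) is the equalizer of \(H^*(Z')\rightrightarrows H^*(Z'')\).

Each fiber of the covering \(\cL Z'\rightarrow\cL Z\) is the fixed set of an action of \(W\) on a set of cardinality prime to \(p\).
So it has cardinality prime to \(p\), and \(H^*(\cL Z)\) is the equalizer of \(H^*(\cL Z')\rightrightarrows H^*(\cL Z'')\).
The claim follows from the exactness of \(T_W\).
\end{proof}

For a pair \((B,A)\) we define
\[h_k(B,A)=\varprojlim H_k(\cL Z_B,\cL Z_A;\Z_p),\]
where the limit runs over all maps from \((B,A)\) to pairs \((Z_B,Z_A)\) of admissible spaces.
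A map \(f:(J,J')\times BW\rightarrow(B,A)\) induces by adjunction a homomorphism
\[f_\#:H_k(J,J';\Z)\rightarrow h_k(B,A).\]
The first property below is a reformulation of Lannes' exactness theorem; compare \cite{Mo} and the discussion of atomic spaces in \cite{Lu}.

\begin{lemma}
\label{lem:h}
The functor \(h_*\) has the following properties.
\begin{enumerate}
\item It has the long exact sequence of a pair, and the maps \(f_\#\) commute with the boundary maps.
A map of pairs which is an isomorphism in mod \(p\) homology induces an isomorphism on \(h_*\).
In particular, \(h_*\) is a generalized homology theory.
\item If \(H^k(B)=0\) for \(k>N\), then \(h_k(B)=0\) for \(k>N\).
\item If a finite group \(\Gamma\) acts on \((B,A)\) and \(\pi\) is the map to the homotopy orbits, then there is a map \(\tau:h_*(B_{h\Gamma},A_{h\Gamma})\rightarrow h_*(B,A)\) with \(\tau\pi_*=\sum_{\gamma\in\Gamma}\gamma_*\).
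\item A map \(\mu:BW\times B\rightarrow B'\) induces a homomorphism \(h_*(B)\rightarrow h_*(B')\).
It sends \(f_\#z\) to \(f'_\#z\), where \(f'(s,w)=\mu(w,f(s,w))\).
\item A map from \(B\) to an admissible space \(Z_0\) splits \(h_*(B)\) into summands indexed by \(\pi_0(\cL Z_0)\).
If \(J\) is connected and \(s\in J\), the image of \(f_\#\) lies in the summand indexed by \(f(s,-)\).
\end{enumerate}
\end{lemma}
\begin{proof}
The groups in the inverse system are compact, so the limit is exact. This gives the long exact sequence.
Evaluation induces maps \(T_WH^*(Z_B,Z_A)\rightarrow H^*(\cL Z_B,\cL Z_A)\) which are compatible with the long exact sequences.
They are isomorphisms by Lemma~\ref{lem:lannes} and the five lemma.
By \eqref{eq:colim} we get
\[T_WH^*(B,A)\cong\varinjlim H^*(\cL Z_B,\cL Z_A).\]
Therefore the right hand side inverts mod \(p\) equivalences, and it vanishes above degree \(N\) in the situation of (2).
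Both statements carry over to the coefficients \(\Z/p^a\) by induction, and then to \(\Z/p^\infty\).
Now (1) and (2) follow by Pontrjagin duality.

If \(\Gamma\) acts on \(B\), every map \(B\rightarrow Z\) factors through the \(\Gamma\)-map \(B\rightarrow\prod_\Gamma Z\).
So \(h_*(B)\) can be computed from the \(\Gamma\)-maps to admissible \(\Gamma\)-spaces \(Z\).
The spaces \(Z_{h\Gamma}\) are the admissible spaces between \(B_{h\Gamma}\) and \(B\Gamma\), so they compute \(h_*(B_{h\Gamma})\).
The same holds for pairs.
The map \(\cL Z\rightarrow\cL(Z_{h\Gamma})\) is a principal \(\Gamma\)-covering of the union of those components on which the induced homomorphism \(W\rightarrow\Gamma\) is trivial.
Projecting to these components and applying the transfer gives \(\tau\).

For (4), a map \(B'\rightarrow Z\) gives a map \(B\rightarrow\cL Z\), and the diagonal of \(BW\) gives a map \(\cL\cL Z\rightarrow\cL Z\).
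For (5), restrict the limit to the spaces \(Z\) between \(B\) and \(Z_0\).
\end{proof}

\section{Multiplicativity of the index up to Adams operations}
\label{sec:mult}

From now on \(M\) is a closed connected spin manifold of dimension \(n\geq 6\), and \(G\subset\Diff(M)\) contains the identity component.

Let \(M\rightarrow\cE\rightarrow B\) be a smooth fiber bundle over a connected pointed space.
For an admissible space \(Z\) under \(B\), let \(F_Z\) be the homotopy fiber of \(B\rightarrow Z\) at the base point.
Let \(\cE_Z\) be the pull-back of \(\cE\) to \(F_Z\).

\begin{lemma}
\label{lem:fiber}
For every \(p\)-finite spectrum \(\bk\), restriction induces an isomorphism \(\varinjlim_Z\bk^*(\cE_Z)\rightarrow\bk^*(M)\).
\end{lemma}
\begin{proof}
Let \(u:F_Z\rightarrow K(\F_p,k)\) be a map.
Let \(Z'\rightarrow Z\) be the fibration whose fiber over \(z\) is \(\Map(\Pi_z,K(\F_p,k))\), where \(\Pi_z\) is the space of paths from \(z\) to the base point.
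Then \(Z'\) is admissible, and \(u\) defines a lift \(B\rightarrow Z'\).
The map \(u\) factors through the fiber of \(Z'\rightarrow Z\), so it is homotopic to a constant on \(F_{Z'}\).
Hence \(\varinjlim H^*(F_Z)\) is the cohomology of a point.

The group \(\Aut H^*(M)\) is finite.
So for all sufficiently large \(Z\) the monodromy of \(\cE_Z\) on \(H^*(M)\) is trivial.
The colimit of the Serre spectral sequences now proves the lemma for mod \(p\) cohomology.
The general case follows by induction over the Postnikov tower of \(\bk\).
\end{proof}

\begin{cor}
\label{cor:detect}
There is an admissible space \(Z_0\) under \(BG\) such that \(BW\rightarrow BG\rightarrow Z_0\) is essential for every non-trivial homomorphism \(W\rightarrow G\).
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:fiber} to the universal bundle.
It gives a space \(Z_0\) such that a generator of \(H^n(M)\) extends to \(\cE_{Z_0}\), and such that the vertical Pontrjagin classes are nilpotent in \(H^*(\cE_{Z_0})\).

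Suppose that \(BP\rightarrow Z_0\) is null-homotopic for some subgroup \(P\subset G\) of order \(p\).
Then \(BP\rightarrow BG\) lifts to \(F_{Z_0}\), so \(M_{hP}\) has the same two properties.
By the first one and fiber integration, \(H^*(BP)\) injects into \(H^*(M_{hP})\).
So the action is not free, and there is a fixed point.
The tangential representation at this point is non-trivial.
Its total Pontrjagin class is therefore a non-constant polynomial \(\prod(1+a_\nu^2t^2)\) in a generator \(t\in H^2(BP)\).
This contradicts the second property.
\end{proof}

Let \(ku\) denote the \(p\)-completion of connective complex \(K\)-theory, and let \(\Psi\) be its stable Adams operation \(\psi^{p-1}\).
For \(c\geq 1\) put
\[\Theta_c=\prod_{\nu=0}^{nd}\bigl(\Psi-(p-1)^\nu\bigr),\qquad d=(n+1)(c+1).\]
For \(m\geq 2\) let \(\bk_m=\tau_{\leq m}(ku/p^m)\).
This is a \(p\)-finite homotopy ring spectrum under \(ku\), and \(ku\) is the homotopy limit of the \(\bk_m\).

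Now assume that the vertical tangent bundle of \(\cE\) has a spin structure.
Let \(\ind\in ku^{-n}(B)\) be the complexified index of the family of Dirac operators.
We say that a map from a CW complex to a pointed space has \emph{category at most \(c\)} if its source is covered by \(c+1\) open sets on each of which it can be deformed to the base point.

\begin{prop}
\label{prop:vanish}
For all \(c\) and \(m\) there are an admissible space \(Z\) under \(B\) and a class \(\theta\in\bk_m^{-n}(Z)\) such that
\begin{enumerate}
\item \(\theta\) pulls back to the reduction of \(\Theta_c\ind\), and
\item \(f^*\theta=0\) for every map \(f:L\rightarrow Z\) of category at most \(c\).
\end{enumerate}
\end{prop}
\begin{proof}
The ring \(H^*(B\Spin(n);\Z_p)\) is polynomial on finitely many generators of even degree at most \(2n\).
So \(ku^0(B\Spin(n))\) is the power series ring on lifts \(x_1,\dots,x_s\) of these generators.
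Let \(U\in ku^{-n}(MT\Spin(n))\) be the Thom class of the negative of the universal bundle.
The quotients of the skeletal filtration of \(ku^{-n}(MT\Spin(n))\) are the groups \(H^{2\nu}(B\Spin(n);\pi_{2\nu}ku)\), and \(\Psi\) acts on them by \((p-1)^\nu\).
Hence \(\Theta_cU\) has filtration greater than \(2nd\). This gives
\begin{equation}
\label{eq:ideal}
\Theta_cU\in(x_1,\dots,x_s)^d\cdot U.
\end{equation}

Pull the \(x_i\) back to \(\cE\).
Every product of \(n+1\) of them vanishes on \(M\).
By Lemma~\ref{lem:fiber}, there is an admissible space \(Z_1\) under \(B\) such that all these products vanish in \(\bk_m^0(\cE_{Z_1})\).
By \eqref{eq:colim} we may assume that the reduction of \(\Theta_c\ind\) comes from a class \(\theta\) on \(Z_1\).

We now use the Ganea--Schwarz construction.
Let \(N\rightarrow Z_1\) be the fiberwise join of \(c+1\) copies of the path fibration.
The join coordinates give a cover of \(N\times_{Z_1}B\) by \(c+1\) open sets whose maps to \(B\) factor through \(F_{Z_1}\).
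So every product of \(d\) of the \(x_i\) vanishes in the \(\bk_m\)-cohomology of the pull-back of \(\cE\) to \(N\times_{Z_1}B\).

By the family index theorem \cite[Sections 3.7, 3.8]{BERW}, the index over a finite complex is the pull-back of \(U\) along the Pontrjagin--Thom map.
This is a stable map, and it factors through the Thom spectrum of the negative vertical tangent bundle.
By \eqref{eq:ideal}, \(\theta\) therefore vanishes on every finite complex which maps to \(N\times_{Z_1}B\).
Since \(\bk_m\) has finite homotopy groups, there are no phantom classes. So \(\theta\) vanishes on \(N\times_{Z_1}B\).

Regard \(\theta\) as a map to \(\Omega^{\infty+n}\bk_m\).
Let \(Z\rightarrow Z_1\) be the fibration whose fiber over \(z\) is the space of null-homotopies of the constant map \(N_z\rightarrow\Omega^{\infty+n}\bk_m\) with value \(\theta(z)\).
The fibers \(N_z\) of \(N\) are of finite type, so \(Z\) is admissible.
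A null-homotopy of \(\theta\) on \(N\times_{Z_1}B\) is the same as a lift \(B\rightarrow Z\), and \(\theta\) vanishes on \(N\times_{Z_1}Z\) by construction.
Finally, a partition of unity lifts every map \(L\rightarrow Z\) of category at most \(c\) to \(N\times_{Z_1}Z\).
\end{proof}

Let \(\Omega\) be the base point component of \(\Map_*(BW,\Omega^{\infty+n+1}ku)\).
By Atiyah's completion theorem, \(\tilde K^0(BW)\) is the augmentation ideal of \(R(W)\otimes\Z_p\), and \(K^1(BW)=0\).
So \(\Omega\) is a finite product of copies of the \(p\)-completion of \(BU\) or of the infinite unitary group.
In particular, every non-zero element of \(\pi_j(\Omega)\) is detected by a class in \(H^j(\Omega;\Z_p)\).

Let \(J\) be a finite complex, and let \(f:J\times BW\rightarrow\cR^+(M)\) be a map such that all \(f(s,-)\) are null-homotopic.
We define \(\hat f:J\rightarrow\Omega\) by
\[\hat f(s)=\inddiff f(s,-)-\inddiff f(s,*).\]
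Up to homotopy this does not depend on the base metric of the index difference.

\begin{theorem}
\label{thm:secondary}
Assume that \(G\) preserves the orientation and the isomorphism class of the spin structure.
Let \(X\subset\cR^+(M)\) be an open \(G\)-invariant subset which contains the image of \(f\).
Let \(z\in H_i(J;\Z)\) with \(i<c\), and suppose that \(f_\#z=0\) in \(h_i(X_{hG})\).
Then
\[\langle\eta,(\Theta_c\hat f)_*z\rangle=0\qquad\text{for all }\eta\in H^i(\Omega;\Z_p).\]
\end{theorem}
\begin{proof}
The lifts of the elements of \(G\) to the spin structure form an extension \(\tilde G\) of \(G\) by \(\Z/2\).
The map \(X_{h\tilde G}\rightarrow X_{hG}\) is a mod \(p\) equivalence. So \(f_\#z=0\) in \(h_i(X_{h\tilde G})\).

Apply Proposition~\ref{prop:vanish} to the universal bundle over \(B\tilde G\), and let \(Z'\) be the homotopy fiber of \(\theta:Z\rightarrow\Omega^{\infty+n}\bk_m\).
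The Lichnerowicz formula gives a null-homotopy of the index on \(X_{h\tilde G}\), whose restriction to the fiber \(X\) is the index difference \cite[Section 3.8]{BERW}.
We obtain a map \(X_{h\tilde G}\rightarrow Z'\) over \(B\tilde G\rightarrow Z\).
Up to an additive constant, the induced map of fibers \(X\rightarrow\Omega^{\infty+n+1}\bk_m\) is \(\Theta_c\inddiff\).

Consider the principal fibration
\[\cL\Omega^{\infty+n+1}\bk_m\rightarrow\cL Z'\rightarrow\cL Z.\]
Let \(L\) be the \(c\)-skeleton of the component of the constant map in \(\cL Z\).
It is covered by \(c+1\) open sets which contract in \(L\) to the constant map.
Hence the evaluation map \(L\times BW\rightarrow Z\) has category at most \(c\), and the fibration is trivial over \(L\).
The inclusion of the fiber into \(\cL Z'\) is therefore injective on homology in degrees less than \(c\).
It follows that \((\Theta_c\hat f)_*z\) vanishes in \(H_i(\Omega_m;\Z_p)\), where \(\Omega_m\) is the base point component of \(\Map_*(BW,\Omega^{\infty+n+1}\bk_m)\).

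This holds for every \(m\).
The groups \(\pi_k\Omega_m\) are finite, and their inverse limit is the finitely generated \(\Z_p\)-module \(\pi_k\Omega\).
So the tower \((\pi_k\Omega_m)_m\) is pro-isomorphic to \(((\pi_k\Omega)/p^m)_m\).
Induction over the Postnikov towers gives \(\varinjlim_m H^*(\Omega_m;\Z/p^a)=H^*(\Omega;\Z/p^a)\).
Thus the pairing in the theorem vanishes modulo every power of \(p\).
\end{proof}

\section{Families supported in discs}
\label{sec:discs}

Fix a torpedo metric on the disc \(D^n\).
Let \(\cD\) be its path component in the space of positive scalar curvature metrics on \(D^n\) which agree with it on a cylindrical collar.
By Chernysh's surgery theorem (see \cite{EF}), \(\cD\) is weakly equivalent to the component of the round metric in \(\cR^+(S^n)\).
So it is an \(H\)-space \cite{Wa}.
The index difference is additive under gluing \cite[Section 3.4]{BERW}, and in particular it is compatible with this equivalence.
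Our source of families is the following result, in which \(B_{2m}\) is the Bernoulli number.

\begin{theorem}[{\cite[Theorem F]{BERW}}]
\label{thm:berw}
For \(n\geq 6\) and every odd prime \(p\) there is a map \((\Omega_0^{\infty+n+1}KO)_{(p)}\rightarrow\cD_{(p)}\) whose composition with the index difference acts on \(\pi_{4m-n-1}\) as multiplication by \((2^{2m-1}-1)\operatorname{Num}(B_{2m}/2m)\), up to a \(p\)-local unit.
\end{theorem}

Let \(Q\) be the \(l\)-fold smash power of \(BP\), and let \(q:BW\rightarrow Q\) be the projection.
From now on \(j\geq 2\) satisfies \(n+j\equiv 1\bmod 4\).

\begin{lemma}
\label{lem:phi}
\begin{enumerate}
\item There is a pointed map \(\varphi_j:S^j\wedge Q\rightarrow\cD\) with non-zero index difference.
\item The group \(\widetilde{KO}{}^{-n-1}(S^j\wedge Q)\) embeds into the torsion-free group \(\pi_j(\Omega)\). The operation \(\Theta_c\) acts on it as multiplication by a non-zero integer.
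\end{enumerate}
\end{lemma}
\begin{proof}
If \(p-1\) divides \(2m\), then \(2^{2m-1}-1\equiv-1/2\bmod p\).
Moreover, \(p\) divides the denominator of \(B_{2m}\) by the von Staudt--Clausen theorem.
So the factor in Theorem~\ref{thm:berw} is a unit for these \(m\).
Let \(\Lambda\) be the Adams summand of \(KO_{(p)}\) whose homotopy groups lie in the degrees divisible by \(2p-2\).
It follows that the \(\Lambda\)-component of the index difference, \(\cD_{(p)}\rightarrow\Omega_0^{\infty+n+1}\Lambda\), has a section.

The space \(S^j\wedge Q\) is simply connected and its reduced homology is annihilated by \(p\).
So every map from it to \(\cD_{(p)}\) lifts to \(\cD\).
Thus for (1) it suffices to show that \(\tilde\Lambda^{-n-1}(S^j\wedge Q)\neq 0\).
This group is one of the eigenspaces of the action of \(\F_p^\times\) by Adams operations on \(\tilde K^0(Q)=\tilde K^0(BP)^{\otimes l}\).
Since \(\tilde K^0(BP)\) is the regular representation of \(\F_p^\times\) over \(\Z_p\), all these eigenspaces are non-zero.

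The embedding in (2) is given by complexification and \(q^*\).
Write \(n+1+j=2e\), so that \(e\) is odd.
An element of the image has the form \(\beta^eb\), where \(\beta\) is the Bott class and \(b\in\tilde K^0(BW)\).
It is invariant under complex conjugation, so \(\bar b=-b\).
Since \(W\) has exponent \(p\), we have \(\Psi b=\bar b\).
Therefore \(\Psi\) acts by \(-(p-1)^e\), and each factor of \(\Theta_c\) acts by a negative integer.
\end{proof}

Let \(Y\) be a path component of \(\cM_G^+(M)\), and let \(X\subset\cR^+(M)\) be its preimage.
The group \(G\) acts on \(X\) by push-forward.
Let \(V\subset G\) be an elementary abelian \(p\)-group, possibly trivial, which fixes a metric \(g\in X\).

Since \(M\) is connected, the action of \(V\) has a free orbit.
The Gromov--Lawson construction deforms a metric inside an arbitrarily small ball, through metrics of positive scalar curvature, to a metric which contains a small torpedo \cite{GL,EF}.
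We carry it out at one point of the free orbit and transport it to the other points by \(V\).
After rescaling, we may therefore assume that \(g\) is the torpedo metric on a disc whose translates under \(V\) are disjoint.
Inserting metrics from \(\cD\) into these discs gives a map
\[\sigma:\prod_V\cD\rightarrow X,\qquad\text{with}\quad b\cdot\sigma\bigl((u_a)_{a\in V}\bigr)=\sigma\bigl((u_{b^{-1}a})_{a\in V}\bigr)\quad\text{for } b\in V.\]

Orientation-reversing diffeomorphisms change the sign of the index.
For this reason we use a product of two spheres as parameter space:
\[J=S^j\times S^{j+4},\qquad i=\dim J=2j+4.\]
The \(H\)-space structure of \(\cD\) gives a pointed map \(\varphi:J\wedge Q\rightarrow\cD\) which restricts to \(\varphi_j\) and \(\varphi_{j+4}\) up to homotopy.
We define
\begin{equation}
\label{eq:f}
f:J\times BW\rightarrow X,\qquad f(s,w)=\sigma\bigl((\varphi(s\wedge q(w)))_{a\in V}\bigr).
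\end{equation}

\begin{prop}
\label{prop:infinite}
The class \(f_\#[J]\in h_i(X_{hG})\) has infinite order.
\end{prop}
\begin{proof}
Let \(G_1\subset G\) be the subgroup which preserves the orientation and the isomorphism class of every spin structure.
It is normal and of finite index.
Suppose that \(N f_\#[J]=0\) for some \(N>0\).
By Lemma~\ref{lem:h}(3) we get
\begin{equation}
\label{eq:sum}
N\sum_{\phi}(\phi f)_\#[J]=0\in h_i(X_{hG_1}),
\end{equation}
where \(\phi\) runs through a set of representatives for \(G/G_1\).

Let \(c=i+1\).
Let \(\alpha\in\pi_j\Omega\) and \(\alpha'\in\pi_{j+4}\Omega\) be the images under \(\Theta_c\) of the index differences of \(\varphi_j\) and \(\varphi_{j+4}\).
They are non-zero by Lemma~\ref{lem:phi}.
Choose \(\xi\in H^j(\Omega;\Z_p)\) and \(\xi'\in H^{j+4}(\Omega;\Z_p)\) with \(\xi(\alpha)\neq0\) and \(\xi'(\alpha')\neq 0\).

The family \(\phi f\) is obtained by inserting \(\varphi\) into \(|V|\) embedded discs.
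Because \(V\) has odd order, these embeddings either all preserve or all reverse the orientation.
By additivity, \(\Theta_c\widehat{\phi f}\) restricts on the two spheres in \(J\) to \(\pm|V|\alpha\) and \(\pm|V|\alpha'\), with the same sign in both places.
Hence, for a suitable orientation of \(J\),
\[\langle\xi\xi',(\Theta_c\widehat{\phi f})_*[J]\rangle=|V|^2\xi(\alpha)\xi'(\alpha')\]
for all \(\phi\).
The sum of these numbers is not zero.
By Theorem~\ref{thm:secondary}, applied to a disjoint union of copies of \(J\), this contradicts \eqref{eq:sum}.
\end{proof}

\section{Consequences of the slice theorem and the centralizer decomposition}
\label{sec:slice}

By a theorem of Mann and Su \cite{MS}, the ranks of the elementary abelian \(p\)-groups which act effectively on \(M\) are bounded.
In this section \(V=P^r\subset G\) has maximal rank among the elementary abelian \(p\)-subgroups which fix a point of \(X\).
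As model for homotopy orbits we use the classifying space of the action groupoid.

Let \(\cA\) be the category whose objects are the non-trivial subgroups of \(V\) and whose morphisms are all injective homomorphisms.
Let \(\cP\subset\cA\) be the poset given by the inclusions.
For \(A\in\cA\) put
\[I_A=\{(x,\rho)\mid x\in X,\ \rho:A\rightarrow G_x\text{ an injective homomorphism}\}_{hG},\]
where \(G\) acts on \(\rho\) by conjugation. Let
\[\cS=\hocolim_{A\in\cA^{op}}I_A,\qquad\Delta=|\cP|.\]
We write \(\cS_<\) and \(\Delta_<\) for the subspaces obtained by omitting the object \(V\).
Finally, let \(Y^s\subset Y\) be the image of the set of metrics which are fixed by an element of order \(p\) in \(G\).
If \(r=0\), then \(\cS\) and \(Y^s\) are empty.

The next lemma is analogous to Henn's description of the singular locus of an action \cite{He}.

\begin{lemma}
\label{lem:pushout}
The map \((X_{hG},\cS)\rightarrow(Y,Y^s)\) induces an isomorphism in mod \(p\) homology.
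\end{lemma}
\begin{proof}
Let \(\hat Y\) be the double mapping cylinder of \(Y^s\leftarrow\cS\rightarrow X_{hG}\).
We have to show that \(\hat Y\rightarrow Y\) is a mod \(p\) equivalence.

By Ebin's slice theorem (\cite{Eb}, see also \cite[Section 4]{Wi}), each orbit \(Gx\subset X\) has a neighborhood \(G\times_KO\).
Here \(K=G_x\) is a compact Lie group, \(G\rightarrow G/K\) has local sections, and \(O\) is an arbitrarily small invariant convex open neighborhood of zero in a linear representation of \(K\).
The sets \(O/K\) are contractible and form a basis of the topology of \(Y\).
Both \(Y\) and \(\hat Y\) are weakly equivalent to the homotopy colimits of their parts over these sets \cite[Proposition 4.6]{DI}.
So it suffices to show that the part of \(\hat Y\) over \(O/K\) is mod \(p\) acyclic.

If \(K\) has no element of order \(p\), it is finite of order prime to \(p\).
The part in question is then equivalent to \(BK\), which is mod \(p\) acyclic.
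Otherwise, the radial contraction of \(O\) identifies it with the double mapping cylinder of
\[*\longleftarrow\hocolim_{A\in\cA^{op}}\Inj(A,K)_{hK}\longrightarrow BK.\]
The space \(\Inj(A,K)_{hK}\) is the disjoint union, over the conjugacy classes of injections \(\rho:A\rightarrow K\), of the classifying spaces of the centralizers of \(\rho(A)\).
By the choice of \(r\), every non-trivial elementary abelian \(p\)-subgroup of \(K\) occurs as some \(\rho(A)\).
So the map on the right is the centralizer decomposition of \(BK\).
It is a mod \(p\) equivalence by the main theorem of \cite{JM}.
\end{proof}

For the rest of this section let \(r\geq 1\).
The complex \(\Delta_<\) is the Tits building of \(V\), and \(\Delta\) is the cone on it.
By the Solomon--Tits theorem, \(\Delta/\Delta_<\) is equivalent to a finite wedge of \((r-1)\)-spheres.
Let \(\St=H_{r-1}(\Delta,\Delta_<;\Z)\).
Restricting homomorphisms from \(V\) to its subgroups gives a map \((\Delta,\Delta_<)\times I_V\rightarrow(\cS,\cS_<)\), and hence a map
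\[\pi_*:\St\otimes h_k(I_V)\rightarrow h_{k+r-1}(\cS,\cS_<).\]
The group \(\Gamma=\Aut(V)\) acts on \(\St\), and it acts on \(I_V\) by \(\gamma(x,\rho)=(x,\rho\gamma^{-1})\).
The following argument is standard for such decompositions; compare \cite{Ol}.

\begin{lemma}
\label{lem:top}
If \(\pi_*y=0\), then \(\sum_{\gamma\in\Gamma}\gamma_*y=0\).
\end{lemma}
\begin{proof}
Composition of homomorphisms gives a map of diagrams \((\Inj(A,V)\times I_V)_{h\Gamma}\rightarrow I_A\).
It is an equivalence for \(A=V\).
The simplices of the homotopy colimit which involve the object \(V\) depend only on the value of the diagram at \(V\).
So the induced map of homotopy colimits is a homology isomorphism relative to the parts where \(V\) is omitted.

The homotopy colimit of the first diagram is \((|\cA/V|\times I_V)_{h\Gamma}\).
Taking images gives a \(\Gamma\)-equivariant equivalence \(\cA/V\rightarrow\cP\).
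Hence \(h_*(\cS,\cS_<)\cong h_*(((\Delta,\Delta_<)\times I_V)_{h\Gamma})\), and \(\pi_*\) corresponds to the projection to the homotopy orbits.
Now apply Lemma~\ref{lem:h}(3).
\end{proof}

We also need a computation for one finite \(V\)-complex.
Let \(SP\) be the unreduced suspension of \(P\). Its points are written \([a,t]\), with \(a\in P\) and \(t\in[0,1]\).
Let \(C=(SP)^r\), with the product action of \(V\).
Then \(C/V=[0,1]^r\), the action is free exactly over the interior of the cube, and \(C^V=\{0,1\}^r\).
Put
\[\cS'=\hocolim_{A\in\cP^{op}}(C^A)_{hV},\]
and define \(\cS'_<\) by omitting \(V\).
The map from \(\hocolim_AC^A\) to the non-free part of \(C\) is an equivalence, because the poset of non-trivial subgroups of a non-trivial isotropy group is contractible.
So there is a unique class \(z\in H_r(C_{hV},\cS';\Z)\) which maps to the fundamental class of \(([0,1]^r,\partial[0,1]^r)\).
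We have
\[H_{r-1}(\cS',\cS'_<;\Z)=H_{r-1}((\Delta,\Delta_<)\times C^V\times BV;\Z)=\St\otimes H_0(C^V;\Z).\]
Write the image of \(\partial z\) in this group as \(\sum_{v\in\{0,1\}^r}b_v\otimes v\).

\begin{lemma}
\label{lem:cube}
The element \(b_0\in\St\) is non-zero.
\end{lemma}
\begin{proof}
The class \(\partial z\) maps to the fundamental class of the boundary of the cube, so it is rationally non-zero.
Each \(C^A/V\) is a disjoint union of faces of the cube.
So the rational homology of \((C^A)_{hV}\) is concentrated in degree zero.
Since \(\Delta_<\) has dimension \(r-2\), it follows that \(H_{r-1}(\cS'_<;\Q)=0\).
Hence some \(b_v\) is non-zero.
The reflections \(t\mapsto 1-t\) of the factors of \(C\) are \(V\)-equivariant, preserve \(z\) up to sign, and act transitively on \(C^V\).
So all \(b_v\) are non-zero.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and \ref{thm:index}}
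\label{sec:proofs}

We keep the notation of the last two sections, with \(V=P^r\) of maximal rank.
We now specify
\[W=P\times(P\times P)^r,\qquad\text{so that } l=2r+1.\]
Theorem~\ref{thm:main} will follow from the next result, in which \(T^r=(S^1)^r\).

\begin{prop}
\label{prop:main}
There is a map \(F:J\times T^r\times BW\rightarrow Y\) which is constant on \(*\times T^r\times BW\) and satisfies \(F_\#[J\times T^r]\neq 0\) in \(h_{i+r}(Y)\).
\end{prop}
\begin{proof}
If \(r=0\), then \(X_{hG}\rightarrow Y\) is a mod \(p\) equivalence by Lemma~\ref{lem:pushout}.
By Proposition~\ref{prop:infinite} we can take the family \eqref{eq:f}.
So let \(r\geq 1\).

\emph{Step 1: Construction of \(F\).}
Choose a contraction \(\kappa_t:EP\rightarrow EP\), with \(\kappa_0\) the identity and \(\kappa_1\) the constant map to the base point.
Define \(q_0,q_1:EP\times EP\times SP\rightarrow BP\wedge BP\) by
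\[q_0(y,y',[a,t])=[\kappa_t(ay)]\wedge[y'],\qquad q_1(y,y',[a,t])=[y]\wedge[\kappa_t(ay')].\]
For \(t=0\) both maps equal \([y]\wedge[y']\). For \(t=1\) both equal the base point.

For \(\epsilon\in\{0,1\}^r\) let \(\chi_\epsilon:W\rightarrow V\) be the homomorphism whose \(\nu\)-th component is the projection from the \(\nu\)-th factor \(P\times P\) onto the first coordinate if \(\epsilon_\nu=0\), and onto the second coordinate if \(\epsilon_\nu=1\).
The \(\chi_\epsilon\) are surjective and have pairwise different kernels.

Write the points of \(EW=EP\times(EP\times EP)^r\) as \(y=(y_0,\dots,y_r)\), and those of \(C\) as \(x=(x_1,\dots,x_r)\).
Define \(u_\epsilon:J\times EW\times C\rightarrow\cD\) and \(\phi_\epsilon:J\times EW\times C\rightarrow X\) by
\begin{align*}
u_\epsilon(s,y,x)&=\varphi\bigl(s\wedge[y_0]\wedge q_{\epsilon_1}(y_1,x_1)\wedge\dots\wedge q_{\epsilon_r}(y_r,x_r)\bigr),\\
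\phi_\epsilon(s,y,x)&=\sigma\bigl((u_\epsilon(s,y,a^{-1}x))_{a\in V}\bigr).
\end{align*}
We have \(u_\epsilon(s,wy,x)=u_\epsilon(s,y,\chi_\epsilon(w)x)\). Therefore
\begin{equation}
\label{eq:equiv}
\phi_\epsilon(s,wy,bx)=\chi_\epsilon(w)b\cdot\phi_\epsilon(s,y,x)\qquad\text{for } w\in W,\ b\in V.
\end{equation}
So \(\phi_\epsilon\) induces a map \(F_\epsilon:J\times[0,1]^r\times BW\rightarrow Y\), which sends the part over the boundary of the cube to \(Y^s\).

On the faces \(t_\nu=0\) and \(t_\nu=1\) the map \(F_\epsilon\) does not depend on \(\epsilon_\nu\).
Regard \(S^1\) as two intervals glued along their end points.
Then \(T^r\) is a union of \(2^r\) cubes indexed by \(\epsilon\), and the \(F_\epsilon\) fit together to a map \(F\).
It is constant for \(s=*\).

Assume from now on that \(F_\#[J\times T^r]=0\).

\emph{Step 2: A relation in \(\St\otimes h_i(I_V)\).}
We identify \(BW\) with \((EW)_{hW}\).
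By \eqref{eq:equiv}, \(\phi_\epsilon\) maps \(J\times EW\times C^A\) to metrics fixed by \(A\).
Pairing these metrics with the inclusion \(A\rightarrow G\) and passing to homotopy orbits, we obtain a map of pairs
\[\Phi_\epsilon:J\times(C_{hV},\cS')\times BW\rightarrow(X_{hG},\cS).\]
It covers \(F_\epsilon\) and sends the part over \(\cS'_<\) to \(\cS_<\).

The image of \(F_\#[J\times T^r]\) in \(h_{i+r}(Y,Y^s)\) is the sum, with signs, of the contributions of the \(2^r\) cubes.
By Lemmas~\ref{lem:pushout} and \ref{lem:h}(1), our assumption therefore implies
\[\sum_\epsilon\pm(\Phi_\epsilon)_\#([J]\times z)=0\in h_{i+r}(X_{hG},\cS).\]
Apply the boundary map and pass to \(h_{i+r-1}(\cS,\cS_<)\).
Then \(z\) is replaced by \(\sum_vb_v\otimes v\).
At a vertex \(v\neq 0\) the map \(\phi_\epsilon\) is independent of \(s\in J\), so this vertex does not contribute.
At the vertex \(0\) we get a map \(f_\epsilon:J\times BW\rightarrow I_V\).
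It is induced by the map
\[(s,y)\mapsto\bigl(f(s,[y]),\,V\hookrightarrow G\bigr)\]
on \(J\times EW\), together with the homomorphism \(\chi_\epsilon:W\rightarrow G\).
Here \(f\) is the family \eqref{eq:f}.
Thus \(\pi_*\) annihilates \(\sum_\epsilon\pm b_0\otimes(f_\epsilon)_\#[J]\).
By Lemma~\ref{lem:top},
\begin{equation}
\label{eq:relation}
\sum_{\gamma\in\Gamma}\sum_\epsilon\pm\,\gamma b_0\otimes(\gamma f_\epsilon)_\#[J]=0\in\St\otimes h_i(I_V).
\end{equation}

\emph{Step 3: Separating the summands.}
There is a map \(BV\times I_V\rightarrow X_{hG}\), induced by the following functor of groupoids.
It sends the object \((x,\rho)\) to \(x\), and it sends the morphism \((a,\phi)\in V\times G\) starting at this object to \(\phi\rho(a)\).
Composing with the homomorphism \(w\mapsto\chi_0(w)^{-1}\), we get a map \(\mu:BW\times I_V\rightarrow X_{hG}\).
By Lemma~\ref{lem:h}(4) it induces a homomorphism \(h_i(I_V)\rightarrow h_i(X_{hG})\).

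This homomorphism sends \((\gamma f_\epsilon)_\#[J]\) to \((f_{\gamma,\epsilon})_\#[J]\).
Here \(f_{\gamma,\epsilon}:J\times BW\rightarrow X_{hG}\) is induced by \((s,y)\mapsto f(s,[y])\), together with the homomorphism
\[W\rightarrow V\subset G,\qquad w\mapsto\chi_\epsilon(w)\cdot\gamma^{-1}(\chi_0(w))^{-1}.\]
Comparing kernels, we see that the latter is trivial if and only if \(\epsilon=0\) and \(\gamma=1\).
In that case \(f_{\gamma,\epsilon}\) is the composition of \(f\) with \(X\rightarrow X_{hG}\).

Now split \(h_i(X_{hG})\) as in Lemma~\ref{lem:h}(5), using the map \(X_{hG}\rightarrow BG\rightarrow Z_0\) from Corollary~\ref{cor:detect}.
Project to the summand indexed by the constant map.
By that corollary, all terms of \eqref{eq:relation} with \((\gamma,\epsilon)\neq(1,0)\) are sent to zero.
What remains is
\[b_0\otimes f_\#[J]=0\in\St\otimes h_i(X_{hG}).\]
The group \(\St\) is free abelian, \(b_0\neq 0\) by Lemma~\ref{lem:cube}, and \(f_\#[J]\) has infinite order by Proposition~\ref{prop:infinite}.
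This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number \(r\) and the group \(W\) do not depend on \(j\), and \(j\) can be chosen arbitrarily large.
So Proposition~\ref{prop:main} shows that \(h_k(Y)\neq 0\) for infinitely many \(k\).
By Lemma~\ref{lem:h}(2), this proves the second statement.

Suppose that multiplication by \(p\) on \(\pi_k(Y)\) is bijective for all \(k\geq j\), where \(j\) is as before.
Then the \((j-1)\)-connected cover of \(Y\) is mod \(p\) acyclic, so \(h_{i+r}\) vanishes on it.
But \(F\) factors through the \((j-1)\)-connected complex \(J\wedge(T^r\times BW)_+\), and hence lifts to this cover.
This contradicts Proposition~\ref{prop:main} and proves the first statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Here we take \(W=P\), so that \(Q=BP\).

Assume (1), and consider a map \(S^j\wedge BP\rightarrow X\) with non-zero index difference.
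Let \(f:S^j\times BP\rightarrow X\) be its composition with the projection.
By Lemma~\ref{lem:phi}(2), \(\Theta_{j+1}\hat f\) is a non-zero element of \(\pi_j(\Omega)\).
So \(f_\#[S^j]\neq 0\) in \(h_j(X_{hG})\) by Theorem~\ref{thm:secondary}.
By Lemma~\ref{lem:pushout} this group is isomorphic to \(h_j(Y)\).
Hence the map is essential in \(Y\).

Conversely, suppose that a subgroup \(P\subset G\) of order \(p\) fixes a metric in \(X\).
Let \(\sigma\) be the map from Section~\ref{sec:discs} for \(V=P\).
By additivity and Lemma~\ref{lem:phi}, the family
\[S^j\wedge BP\rightarrow X,\qquad x\mapsto\sigma\bigl((\varphi_j(x))_{a\in P}\bigr),\]
has index difference \(\pm p\cdot\inddiff(\varphi_j)\neq 0\).
Let \(\kappa_t\) be a contraction of \(EP\) as above.
The map
\[S^j\times EP\times[0,1]\rightarrow X,\qquad(s,y,t)\mapsto\sigma\bigl((\varphi_j(s\wedge[\kappa_t(a^{-1}y)]))_{a\in P}\bigr),\]
is \(P\)-equivariant.
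It induces a null-homotopy of the composition \(S^j\wedge BP_+\rightarrow S^j\wedge BP\rightarrow Y\).
The first of these two maps has a homotopy section.
So the family is null-homotopic in \(Y\), and (2) fails.
\end{proof}

\end{document}
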